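\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[textwidth=17cm,textheight=22cm,hmarginratio=1:1]{geometry}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\fluct}{fluct}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title[Extremes in Polyanalytic Ginibre ensembles]{A limit theorem for the maximum of the characteristic polynomial in Polyanalytic Ginibre ensembles}
\author{Claude}
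\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the logarithmic potential of planar free fermions at higher Landau levels. For Polyanalytic Ginibre ensembles of full and of pure type, we prove that its centred maximum converges in law to a Gumbel variable shifted by critical Gaussian multiplicative chaos. Positive powers of the characteristic polynomial converge to multiplicative chaos in the subcritical, critical and frozen phases. The same holds for every isotropic, translation invariant determinantal process with a rapidly decaying projection kernel. No matrix model, Coulomb interaction or analyticity is used: the proof rests on an integration by parts formula for Slater determinants, which lets us replace the potential by a Gaussian field one scale at a time.
\end{abstract}
\maketitle

\section{Introduction}

One may regard the Ginibre ensemble as the spectrum of a matrix, as a Coulomb gas, or as a system of fermions in the lowest Landau level. The last description extends to higher levels, where it gives the \emph{Polyanalytic Ginibre ensembles} \cite{HH}. Haimi and Wennman \cite{HW} proved that the smooth linear statistics of these processes are asymptotically normal. Thus, on macroscopic scales, the potential generated by the particles is a log-correlated Gaussian field. In this paper we follow the potential down to the distance between particles, precisely enough to find the law of its maximum.

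Fix $q\ge1$ and consider the subspaces
\[
\mathrm{Pol}_{n,q}=\mathrm{span}\{\bar z^rz^j:\ 0\le j<n,\ 0\le r<q\},\qquad
\delta\mathrm{Pol}_{n,q}=\mathrm{Pol}_{n,q}\ominus\mathrm{Pol}_{n,q-1}
\]
of $L^2(e^{-n|z|^2}dz)$, where $dz$ is area measure. The associated determinantal processes $(\lambda_j)$ are the ensembles of \emph{full type} and of \emph{pure type}. According to \cite[Theorem 1.1]{HW} and its proof, for real $g\in C_0^\infty(\C)$ the centred sum $\sum g(\lambda_j)$ converges, in law and with its variance, to a normal variable of variance
\begin{equation}\label{eq:HW}
\frac{\kappa}{4\pi}\int_\D|\nabla g|^2dz+\frac\rho2\sum_{k\in\mathbb Z}|k||\hat g(k)|^2,\qquad
(\kappa,\rho)=\begin{cases}(q,q)&\text{full type},\\(2q-1,1)&\text{pure type}.\end{cases}
\end{equation}
Here $\hat g(k)$ are the Fourier coefficients of $g$ on $\partial\D$. We call $p_n(z)=\prod_j(z-\lambda_j)$ the characteristic polynomial, and put
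\[
X_n(z)=\sqrt{2/\kappa}\,\big(\log|p_n(z)|-\E\log|p_n(z)|\big).
\]
By \eqref{eq:HW} and Green's formula, $X_n$ converges on $\D$ to the Gaussian field $X$ with covariance
\[
\log\frac1{|z-w|}+\frac{\kappa-\rho}{2\kappa}\log|1-z\bar w|.
\]
Let $X^{(r)}$ be the mollification of $X$ at scale $r$ by a fixed radial bump. The \emph{multiplicative chaos} measures of $X$ are
\[
M_\gamma=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma X^{(r)}}dz\quad(0<\gamma<2),\qquad
M_2=\lim_{r\to0}\sqrt{\log(1/r)}\;r^2e^{2X^{(r)}}dz .
\]
For $\gamma>2$, we let $M_\gamma$ be the atomic random measure determined by
\begin{equation}\label{eq:frozen}
\E\big[e^{-M_\gamma(\psi)}\,\big|\,X\big]=\exp\big(-M_2(\psi^{2/\gamma})\big),\qquad\psi\ge0 .
\end{equation}

\begin{thm}\label{thm:main}
For each $q\ge1$ and either type, there are constants $c_*,c_\gamma\in(0,\infty)$ such that the following holds as $n\to\infty$.

{\rm(i)} If $D\neq\emptyset$ is open, $\overline D\subset\D$, and $\partial D$ has area zero, then for all real $y$,
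\[
\Prob\Big(\sup_DX_n\le\log n-\tfrac34\log\log n+y\Big)\to\E\exp\big(-c_*e^{-2y}M_2(D)\big).
\]
{\rm(ii)} For every $\gamma>0$, we have $a_{n,\gamma}\,e^{\gamma X_n(z)}dz\to c_\gamma M_\gamma$ in law, for the vague topology on $\D$. Here
\[
a_{n,\gamma}=n^{-\gamma^2/4}\ \ (\gamma<2),\qquad a_{n,2}=\frac{\sqrt{\log n}}n,\qquad a_{n,\gamma}=n^{1-\gamma}(\log n)^{3\gamma/4}\ \ (\gamma>2).
\]
\end{thm}

Part (i) is the planar form of the law predicted by Fyodorov, Hiary and Keating \cite{FHK}. It shows that the stabilizing effect noticed in \cite{HW} governs the extremes too. The centred $\log|p_n|$ reaches height $\sqrt{q-1/2}\,\log n$ when only the $q$th level is filled. It reaches only $\sqrt{q/2}\,\log n$ when the lower levels are filled as well.

The theorem reflects a general property of fermions with a short range kernel. Call a continuous kernel $K_\infty$ of a non-zero orthogonal projection on $L^2(\C)$ \emph{admissible} if
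\begin{gather*}
K_\infty(x+v,y+v)=e^{i\vartheta_v(x)}K_\infty(x,y)e^{-i\vartheta_v(y)}\quad\text{for all $v$ and some real functions }\vartheta_v,\\
|K_\infty(x,y)|\le C_p(1+|x-y|)^{-p}\ \text{ for all }p,\qquad\int_\C u^2|K_\infty(u,0)|^2du=0 .
\end{gather*}
The last condition (isotropy) can always be arranged by a real linear change of variables. We set
\begin{equation}\label{eq:kappa}
\kappa=\pi\int_\C|u|^2|K_\infty(u,0)|^2du .
\end{equation}
Examples are all finite sets of Landau levels, and the isotropic Weyl--Heisenberg ensembles \cite{APRT} with a Schwartz window.

\begin{thm}\label{thm:univ}
Let $(y_j)$ be the determinantal process of an admissible kernel. Let the real function $\chi\in C_0^\infty(\C)$ equal $1$ on an open set $\Omega$, and let $X_n(z)$ be the centred version of
\[
\sqrt{2/\kappa}\sum_j\chi(y_j/\sqrt n)\log|z-y_j/\sqrt n|.
\]
Then $X_n$ converges on $\Omega$ to a log-correlated Gaussian field $X$, and Theorem \ref{thm:main} holds with $\Omega$ in place of $\D$. The constants $c_*,c_\gamma$ do not depend on $\chi$.
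\end{thm}

For $q=1$, the limit \eqref{eq:HW} is due to Rider and Vir\'ag \cite{RV}. Lambert \cite{La} found the leading order of the maximum for Ginibre matrices, and this was extended to Coulomb gases in \cite{LLZ} and to i.i.d.\ matrices in \cite{CL1}. Subcritical chaos was obtained by Bourgade, Dubach, Hartung and Keles \cite{BDHK} for normal matrices; see also \cite{CL2,KL}. Critical chaos for i.i.d.\ matrices is treated in \cite{CFG}. Convergence in law of the maximum is known for Gaussian fields \cite{Mad} and for the circular $\beta$-ensemble \cite{PZ}. The planar results just listed all concern a matrix model or a Coulomb gas, and none of them applies when $q\ge2$. For those ensembles we are not aware of an earlier result even on the leading order of the maximum.

Our argument does not use cumulants. It starts from an exact covariance formula (Proposition \ref{prop:ibp}) in which a single particle is moved a short distance. The formula comes from the commutator of the test function with the projection, a free fermion counterpart of the quasi-adiabatic generator \cite{Ha}. Near a high point of the potential the process is exponentially tilted, and we control the tilted kernel with the identity of Kerzman and Stein \cite{KS}. These two tools allow a Stein--Slepian interpolation, which replaces the fluctuations at $e^t$ particle spacings by Gaussian ones at a cost summable in $t$. (For Gaussian replacement in fields built from independent variables, see \cite{CG}.) What is left is a Gaussian field plus independent microscopic noise, to which we apply a theorem of Bertacco and Hairer \cite{BH}. We also use Bramson's barrier method in the form of \cite{BDZ}, and subharmonicity as in \cite{La}.

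The constants $c_*$ and $c_\gamma$ are not computed. We keep $q$ fixed and $D$ away from the edge, and it would be interesting to remove either restriction.

Section \ref{sec:prelim} sets up a framework that covers both theorems and collects the Gaussian results we need. Section \ref{sec:ibp} contains the integration by parts formula and the study of tilted kernels. The replacement error is estimated in Section \ref{sec:est}, and the theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We work in microscopic coordinates $x=Rz$, where $R=\sqrt n$, and write $T=\log R$, $f_R=f(\cdot/R)$ and $\br u=1+|u|$. A point process is a counting measure $\mu$, and $\fluct g=\mu(g)-\E\mu(g)$. The letter $Q$ denotes a unit square of the lattice $\mathbb Z^2$. We write $\varrho(u)$ for a bounded decreasing function of $|u|$ that decays faster than every power. Like the constants $C$ and $c$, it may change from line to line. Put $a=\sqrt{2/\kappa}$ and
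\[
\cD(g,b)=\frac\kappa{4\pi}\int\nabla g\cdot\nabla b,\quad m_T=2T-\tfrac34\log(1+T),\quad
\cN_\gamma(T)=\begin{cases}e^{-(2+\gamma^2/2)T},&\gamma<2,\\ \sqrt{1+T}\,e^{-4T},&\gamma=2,\\ e^{-\gamma m_T},&\gamma>2.\end{cases}
\]
Then $R^2\cN_\gamma(T)/a_{n,\gamma}$ has a positive limit, and $m_T-\log n+\frac34\log\log n$ has a finite limit.

\subsection{Ensembles with a bulk}
Let $\mu$ be the determinantal process of a finite rank orthogonal projection $P=P_R$ on $L^2(\C)$ with continuous kernel $K=K_R$. Let $K_\infty$ be admissible, and let the real function $\chi\in C_0^\infty(\C)$ equal $1$ on an open set $\Omega$. We consider two conditions.

(A) The kernels $K_R$ are uniformly bounded. For every compact $U\subset\Omega$ and every $p$,
\[
|K_R(x,y)-K_\infty(x,y)|\le CR^{-p}\br{x-y}^{-p},\qquad x\in RU,\ y\in\C .
\]
(B) For every smooth real $f$ supported in $\supp\chi$, the variables $\fluct f_R$ have bounded variances and converge in law to a centred normal variable $\cG(f)$.

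\begin{thm}\label{thm:gen}
Assume {\rm(A)} and {\rm(B)}. Then $X_n(z)=a\fluct\big(\chi\log|z-\cdot|\big)_R$ converges on $\Omega$ to a log-correlated Gaussian field $X$, and Theorem \ref{thm:main} holds with $\Omega$ in place of $\D$. The constants $c_*,c_\gamma$ depend on the ensemble only through $K_\infty$.
\end{thm}

\begin{lemma}\label{lem:examples}
{\rm(a)} The Polyanalytic Ginibre ensembles, dilated by $R$, satisfy {\rm(A)} with $\Omega=\D$. The values of $\kappa$ in \eqref{eq:HW} and \eqref{eq:kappa} agree, and $K_R(y,y)\le Ce^{-c|y|^2}$ for $|y|\ge2R$.

{\rm(b)} For every admissible $K_\infty$ and every disk $\Omega$ there are projections $P_R$ satisfying {\rm(A)}. If $U\subset\Omega$ is compact, then on $RU$ the processes of $K_R$ and $K_\infty$ are within total variation distance $O(R^{-p})$ for all $p$.
\end{lemma}

\begin{proof}
(a) By \cite{HH,HW}, level $r+1$ contributes the kernel $\sum_{j<n}e_{j,r}(x)\overline{e_{j,r}(y)}$, where
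\[
e_{j,r}(x)=(\pi j!\,r!)^{-1/2}e^{-|x|^2/2}(\bar x-\partial)^rx^j .
\]
The sum over all $j\ge0$ equals $\pi^{-1}L_r(|x-y|^2)e^{x\bar y-(|x|^2+|y|^2)/2}$, with $L_r$ the Laguerre polynomial. The resulting $K_\infty$ are admissible. Their $\kappa$ are $\int_0^\infty sL_{q-1}(s)^2e^{-s}ds=2q-1$ and $\int_0^\infty sL^1_{q-1}(s)^2e^{-s}ds=q$. Expanding the power gives
\[
|e_{j,r}(x)|^2\le C(1+j+|x|^2)^r\sum_{k\le\min(j,r)}e^{-|x|^2}\frac{|x|^{2(j-k)}}{(j-k)!}.
\]
By Poisson tail bounds, $\sum_{j\ge n}|e_{j,r}(x)|^2\le Ce^{-cn}$ on $RU$, and $\sum_{j<n}|e_{j,r}(y)|^2\le Ce^{-c|y|^2}$ for $|y|\ge2R$. Now (A) follows from the Cauchy--Schwarz inequality.

(b) As in \cite{AGR}, let $P_R$ be the spectral projection of the trace class operator $\mathcal T=P_\infty1_{R\Omega}P_\infty$ for the interval $(\frac12,1]$. Then $P_R\le2\mathcal T$ and $0\le P_\infty-P_R\le2(P_\infty-\mathcal T)$. Hence
\[
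K_R(y,y)\le2\int_{R\Omega}|K_\infty(y,u)|^2du,\qquad(K_\infty-K_R)(y,y)\le2\int_{\C\setminus R\Omega}|K_\infty(y,u)|^2du,
\]
and Cauchy--Schwarz again gives (A). Since $P_R\le P_\infty$, the restrictions of the processes to $RU$ can be coupled so that one contains the other \cite{Go}. The expected number of extra points is $O(R^{-p})$.
\end{proof}

\subsection{A decomposition of the logarithm}
Fix a smooth, radially decreasing, positive definite function $h\ge0$, with $h(0)=1$ and support in $\{|x|\le\delta\}$, where $\delta<\frac12$. A multiple of the convolution square of a radially decreasing bump will do. Define
\[
\ell_t(x)=-\int_{-\infty}^th(e^{-s}x)\,ds=\ell_0(e^{-t}x),\qquad\phi(x)=-\frac{h'(|x|)}{2\pi|x|},\qquad k=2(h-h*\phi).
\]
Then $\phi$ is a smooth radial probability density. The function $\ell_0$ has compact support and $\Delta\ell_0=2\pi(\delta_0-\phi)$, so $\ell_0=\log|\cdot|-\log|\cdot|*\phi$. The function $k$ is smooth, radial, positive definite and supported in $\D$, and $k(0)=2(1+\int_0^\infty hh'\,dr)=1$. Writing $k_t=k(e^{-t}\cdot)$, we find by partial integration that
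\begin{equation}\label{eq:k}
a^2\cD\big(\partial_t\ell_t(x-\cdot),\ell_t(x'-\cdot)\big)=\tfrac12k_t(x-x').
\end{equation}
Fix also a microscopic cutoff $\sigma\le0$. For $t\ge0$ put
\[
b_{t,x}=a(\ell_t-\ell_\sigma)(x-\cdot),\qquad g_{t,x}=\partial_tb_{t,x}=-a\,h(e^{-t}(x-\cdot)).
\]
These are smooth and supported within distance $\delta e^t$ of $x$. Moreover,
\begin{equation}\label{eq:b}
|\nabla^jb_{t,x}(y)|\le C\br{y-x}^{-j}\quad(j=1,2),\qquad\cD(b_{t,x},b_{t,x})=t+O(1).
\end{equation}
Constants may depend on $h$, $\sigma$ and $\gamma$, but not on $t$, $x$ or $R$ unless this is stated.

\subsection{Gaussian fields}
Let $G_\tau(z)$, $\tau\ge0$, be the centred Gaussian field with covariance
\[
\E\, G_\tau(z)G_{\tau'}(z')=\int_0^{\tau\wedge\tau'}k(e^s(z-z'))\,ds .
\]
It is smooth in $z$ and has independent increments in $\tau$. We use four known facts.

(G1) \cite{Be,DRSV1,DRSV2,Po} For $0<\gamma\le2$, the measures $e^{2\tau}\cN_\gamma(\tau)e^{\gamma G_\tau}dz$ converge in probability to a measure $M^\star_\gamma$. It is a constant multiple of the chaos of $G_\infty$ defined by mollification. Almost surely it has full support and no atoms, and it does not charge a given set of area zero. For $\gamma>2$ we define $M_\gamma^\star$ from $M_2^\star$ as in \eqref{eq:frozen}.

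(G2) \cite[Theorem C]{BH} Let $\gamma>2$. Let $W$ be a continuous stationary field, independent of $G$, with a finite range of dependence and $\E e^{\gamma W(0)}<\infty$. Then, for a finite constant $c(W)\ge0$,
\[
e^{2\tau}\cN_\gamma(\tau)\,e^{\gamma(G_\tau(z)+W(e^\tau z))}dz\to c(W)M^\star_\gamma\quad\text{in law}.
\]
(The range of dependence can be normalized to $1$ by dilating $z$, which replaces $k$ by a kernel with smaller support. The case $W=0$ goes back to \cite{MRV}.)

(G3) \cite[Theorem 1.1]{Ac} For a square $D$ and $\tau\ge1$, we have $\Prob(|\max_DG_\tau-m_\tau|\ge A)\le Ce^{-cA}$. The same holds for the field of averages of $G_\tau$ over disks of radius $e^{-\tau}$, which also satisfies the covariance hypotheses of \cite{Ac}.

(G4) \cite{Mal}, \cite[Lemma 2.3]{BDZ} Let $S_s$ be a standard Gaussian random walk, and fix $C_1$. For integers $\tau\ge1$, $i\ge0$ and for $A\ge1$, the event $\mathcal E=\{S_s\le A+C_1\log(1+s\wedge(\tau-s)),\ 1\le s\le\tau\}$ satisfies
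\[
\Prob(\mathcal E)\le CA\tau^{-1/2},\qquad\Prob(\mathcal E,\ A-S_\tau\in[i,i+1])\le CA(1+i)\tau^{-3/2}.
\]

\begin{lemma}\label{lem:barrier}
Let $U$ be compact, $\tau\ge0$ an integer and $A\ge1$. There is an event $\cB_{\tau,A}$, determined by $(G_s)_{s\le\tau}$, with $\Prob(\cB_{\tau,A}^c)\le Ce^{-cA}$ and the following property. Let $z\in U$ and $\beta>0$. Let $\Xi$ belong to the Gaussian space spanned by $G$, with variance and covariances with $G_s(z)$, $s\le\tau$, bounded by $C_0$ in absolute value. Then
\[
\E\big[1_{\cB_{\tau,A}}e^{\beta G_\tau(z)+\Xi}\big]\le Ce^{CA}e^{-2\tau}\cN_\beta(\tau)^{-1},\qquad C=C(\beta,C_0).
\]
\end{lemma}

\begin{proof}
We may assume $\tau\ge1$. Put $v=m_\tau/\tau\le2$ and
\[
\cB_{\tau,A}=\big\{\max_UG_s\le vs+A+C_1\log(1+s\wedge(\tau-s)),\ s=1,\dots,\tau\big\}.
\]
By convexity $m_s\le vs$, so (G3) and a union bound give the probability estimate when $C_1$ is large. In the expectation we keep only the constraint at $z$. Tilting by $e^\Xi$ shifts the walk $G_s(z)$ by at most $C_0$, so we may assume $\Xi=0$.

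For $\beta<2$ we drop the constraint. For $\beta=2$ we tilt by $e^{2G_\tau(z)}$ and apply the first bound in (G4) to $G_s(z)-2s$. For $\beta>2$ we tilt by $e^{vG_\tau(z)}$ and apply the second bound to $G_s(z)-vs$. This gives
\[
\E\big[1_{\cB_{\tau,A}}e^{\beta(G_\tau(z)-m_\tau)}\big]\le Ce^{-v^2\tau/2}\tau^{-3/2}\sum_{i\ge0}A(1+i)e^{(\beta-v)(A-i)} .
\]
It remains to note that $e^{-v^2\tau/2}\le(1+\tau)^{3/2}e^{-2\tau}$.
\end{proof}

\section{Integration by parts}\label{sec:ibp}

Let $N$ be the rank of $P$, and let $\Psi$ be the normalized Slater determinant of an orthonormal basis of its range. Then $|\Psi|^2$ is the joint density of the particles. For a bounded operator $B$ on $L^2(\C)$, let $\widehat B$ be the sum of $B$ acting in each of the $N$ variables. Letting $B$ act on one column of the determinant at a time, we see that $(\widehat B-\tr BP)\Psi$ depends only on $(1-P)BP$ and is orthogonal to $\Psi$, and that
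\begin{equation}\label{eq:onebody}
\|(\widehat B-\tr BP)\Psi\|=\|(1-P)BP\|_{HS}.
\end{equation}
We write configurations as $(y,\xi)\in\C\times\C^{N-1}$.

\begin{prop}\label{prop:ibp}
For bounded real $g$ and any bounded real symmetric function $H$ on $\C^N$,
\[
\E[H\fluct g]=\frac N2\int\overline{\Psi(y,\xi)}\Psi(y',\xi)K(y,y')\big(g(y)-g(y')\big)\big(H(y,\xi)-H(y',\xi)\big)\,dy\,dy'd\xi .
\]
\end{prop}

\begin{proof}
The operator $B=gP-Pg$ is skew-adjoint and $BP=(1-P)gP$. Therefore $\widehat B\Psi=(\fluct g)\Psi$, and so
\[
2\E[H\fluct g]=\int\overline\Psi\,(H\widehat B-\widehat BH)\Psi .
\]
The kernel of $B$ is $(g(y)-g(y'))K(y,y')$, and all $N$ variables contribute equally.
\end{proof}

When $H$ is expanded to first order, the following random variable appears:
\[
\Gamma(g,b)=\frac{\widehat M\Psi}{\Psi},\qquad M(y,y')=\tfrac12\big(g(y)-g(y')\big)\big(b(y)-b(y')\big)K(y,y').
\]
We need to understand it under tilted measures. For bounded continuous real $F$, let $\Prob_F$ be the probability measure proportional to $e^{\mu(F)}\Prob$. It is determinantal, for the orthogonal projection $P_F$ onto $e^{F/2}\operatorname{Ran}P$. We denote its kernel by $K_F$. Its Slater determinant $\Psi_F$ is proportional to $e^{\mu(F)/2}\Psi$, so $\Gamma(g,b)=\widehat{M_F}\Psi_F/\Psi_F$ with $M_F=e^{F/2}Me^{-F/2}$. By \eqref{eq:onebody},
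\begin{equation}\label{eq:Gamma}
\E_F\Gamma(g,b)=\tr(M_FP_F),\qquad\E_F|\Gamma(g,b)-\E_F\Gamma(g,b)|^2\le\|M_F\|_{HS}^2 .
\end{equation}
The symbol $\fluct$ will always refer to centring with respect to $\Prob$.

From now on we assume (A), and $U$ denotes a compact subset of $\Omega$. Let $|x|\le CR$. We call a real function $F\in C^2$ \emph{regular at $x$} if it vanishes for $|y|\ge CR$ and $|\nabla^jF(y)|\le C\br{y-x}^{-j}$ for $j=1,2$. Integration along segments shows that then $\|F\|_\infty\le CT$ and
\begin{equation}\label{eq:reg}
|F(y)-F(y')|\le C\min\big\{\log(2+|y-y'|),\ \br{y-y'}^2\br{y-x}^{-1}\big\}.
\end{equation}
For $t\le T$ the function $b_{t,x}$ is regular at $x$. For $f\in C_0^\infty$, the function $f_R$ is regular at every $x$ with $|x|\le CR$. In that case we are free to take $x$ at distance at least $R$ from $RU$.

\begin{lemma}\label{lem:KS}
If $F$ is regular at $x$, then $K_F(y,y)\le R^C$ for all $y$, and
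\[
|K_F(y,y')-K_\infty(y,y')|\le C\big(\br{y-x}^{-1}+\br{y'-x}^{-1}\big),\qquad y,y'\in RU .
\]
\end{lemma}

\begin{proof}
The extremal property of reproducing kernels gives $K_F(y,y)\le e^{2\|F\|_\infty}K(y,y)\le R^C$.

The operator $A=e^{F/2}Pe^{-F/2}$ is an oblique projection onto the range of $P_F$. Thus $AP_F=P_F$ and $A^*P_F=A^*$. With $B=A^*-A$ we obtain the Kerzman--Stein identity $(1+B)P_F=A^*$, which we write as
\[
(1+B)(P_F-P)=A^*-P-BP .
\]
Since $B$ is skew-adjoint, $\|(1+B)^{-1}\|\le1$. Therefore
\[
\|(K_F-K)(\cdot,y)\|_2\le\|(A^*-P)(\cdot,y)\|_2+\int\|B(\cdot,v)\|_2\,|K(v,y)|\,dv .
\]
The kernels of $A-P$ and $A^*-P$ are $K(u,v)(e^{\pm(F(u)-F(v))/2}-1)$. Let $U'\subset\Omega$ be a compact neighbourhood of $U$. By (A) and \eqref{eq:reg}, the $L^2$ norms of these kernels in $u$ are at most $C\br{v-x}^{-1}$ for $v\in RU'$. They are at most $R^C$ for all $v$. If $y\in RU$, then $|K(v,y)|\le\varrho(v-y)$, and $|v-y|\ge cR$ when $v\notin RU'$. Hence
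\[
\|(K_F-K)(\cdot,y)\|_2\le C\br{y-x}^{-1},\qquad y\in RU.
\]
The pointwise bound follows from (A), because $K_F(y,y')$ and $K(y,y')$ are the inner products of the corresponding columns.
\end{proof}

We apply the lemma on $U'$, and use the bound $R^C$ off $RU'$. This yields
\begin{equation}\label{eq:dens}
K_F(y,y)\le C\br{\dist(y,RU)}^C,\qquad y\in\C,
\end{equation}
and, whenever $y$ or $y'$ lies in $RU$,
\begin{equation}\label{eq:KK}
\big|K(y,y')K_F(y',y)-|K_\infty(y,y')|^2\big|\le\varrho(y-y')\br{y-x}^{-1}.
\end{equation}
Suppose that $g=g_{t,x}$ is supported in $RU$, and write $\zeta(y)=\varrho(\dist(y,\supp g))$. The difference $g(y)-g(y')$ vanishes unless $y$ or $y'$ lies in $\supp g$. Consequently
\begin{equation}\label{eq:zeta}
|g(y)-g(y')||K(y,y')|\le e^{-t}\zeta(y)\varrho(y-y'),\quad\int\zeta\le Ce^{2t},\quad\sup_{x'}\int\frac{\zeta(y)\,dy}{\br{y-x'}^{2}}\le C(1+t).
\end{equation}

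\begin{lemma}\label{lem:tilt}
Let $F$ be regular at $x$.

{\rm(a)} If $g$ is regular at $x$ and supported in $RU$, then
\[
\log\E_Fe^{\fluct g}=\cD(g,F)+\tfrac12\cD(g,g)+O\big(\br{\dist(x,RU)}^{-1}\big).
\]
{\rm(b)} If $g=g_{t,x}$ is supported in $RU$, and $b$ is regular at some point $x'$, then
\[
\E_F\Gamma(g,b)=\cD(g,b)+O\big((1+t)e^{-t}\big).
\]
{\rm(c)} For the same $g$ and any bounded $b$,
\[
\E_F|\Gamma(g,b)-\E_F\Gamma(g,b)|^2\le e^{-2t}\iint\zeta(y)\varrho(y-y')|b(y)-b(y')|^2dy\,dy' .
\]
\end{lemma}

\begin{proof}
Part (c) follows from \eqref{eq:Gamma}, \eqref{eq:reg} and \eqref{eq:zeta}. For (b), we have by \eqref{eq:Gamma}
\[
\E_F\Gamma(g,b)=\frac12\iint\big(g(y)-g(y')\big)\big(b(y)-b(y')\big)e^{(F(y)-F(y'))/2}K(y,y')K_F(y',y)\,dy\,dy' .
\]
We replace the exponential by $1$, then $KK_F$ by $|K_\infty|^2$, and finally the two differences by their linear Taylor terms at $y$. By \eqref{eq:reg}, \eqref{eq:KK} and \eqref{eq:zeta}, each step changes the integrand by at most
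\[
e^{-t}\zeta(y)\varrho(y-y')\big(\br{y-x}^{-2}+\br{y-x'}^{-2}\big).
\]
This has integral $O((1+t)e^{-t})$. What remains equals $\cD(g,b)$, by isotropy and \eqref{eq:kappa}.

For (a), take $H=e^{\mu(F)}$ in Proposition \ref{prop:ibp}. Since $N\int\overline{\Psi_F(y,\xi)}\Psi_F(y',\xi)d\xi=K_F(y',y)$, we get
\[
\E_F\fluct g=\iint\big(g(y)-g(y')\big)\sinh\Big(\frac{F(y)-F(y')}2\Big)K(y,y')K_F(y',y)\,dy\,dy' .
\]
We linearize the hyperbolic sine and proceed as before. The errors in the integrand are now at most $\varrho(y-y')\varrho(\dist(y,RU))\br{y-x}^{-3}$. Thus $\E_F\fluct g=\cD(g,F)+O(\br{\dist(x,RU)}^{-1})$. Apply this to $F+sg$ and integrate over $0\le s\le1$.
\end{proof}

\section{Estimation of the replacement error}\label{sec:est}

Fix $\gamma>0$, a real $f\in C_0^\infty(\C)$ and a compact set $U_0\subset\Omega$. Choose $\delta$ so small that the closed $2\delta$-neighbourhood $U$ of $U_0$ lies in $\Omega$. We work under $\Prob_f:=\Prob_{f_R}$; the tilt will later give us the joint law with the macroscopic part of the potential. For $0\le t\le T$, the part of the potential coming from scales below $e^t$ is
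\[
V_t(x)=\fluct b_{t,x}-\cD(b_{t,x},f_R).
\]
Its derivative in $t$ is $\dot V_t(x)=\fluct g_{t,x}-\cD(g_{t,x},f_R)$.

Given a bounded measurable $\theta\ge0$ supported in $RU_0$, put
\[
w_x=\theta(x)e^{\gamma V_t(x)},\qquad Z=\int w_x\,dx,\qquad H_x=w_xe^{-Z},\qquad\Lambda_x(dx')=\gamma H_x\big(\delta_x(dx')-w_{x'}dx'\big).
\]
The signed measure $\Lambda_x$ is the derivative of $H_x$ with respect to the field $V_t$. Both $H_x$ and the total variation of $\Lambda_x$ are at most $Cw_x/(1+Z)$. The next proposition says that Gaussian integration by parts holds for $\dot V_t$ up to a small error.

\begin{prop}\label{prop:onescale}
Let $x\in RU_0$ and $0\le t\le T$. There is a function $J\ge0$ of the configuration, not depending on $\theta$, such that
\begin{equation}\label{eq:stein}
\Big|\E_f\Big[\dot V_t(x)H_x-\frac12\int k_t(x-x')\Lambda_x(dx')\Big]\Big|\le\E_f\Big[\frac{Jw_x}{1+Z}\Big],
\end{equation}
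and such that $\E_FJ\le Ce^{-t/5}$ for every $F$ which is regular at $x$.
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:ibp} with $g=g_{t,x}$ and $H=e^{\mu(f_R)}H_x$. Moving a particle from $y$ to $y'$ decreases $V_t(x')$ by $d(x')=b_{t,x'}(y)-b_{t,x'}(y')$, and decreases $\mu(f_R)$ by $d_0=f_R(y)-f_R(y')$. Perform the fraction $s\in[0,1]$ of these changes, and mark the resulting quantities by a superscript $s$. By \eqref{eq:reg}, the numbers $w^s_{x'}$, $Z^s$ and $e^{\mu(f_R)^s}$ vary with $s$ by a factor at most $C\br{y-y'}^C$. Direct differentiation gives
\[
|\partial_s^2H^s|\le CH^s(1+Z^s)\Big(d_0^2+d(x)^2+\int d(x')^2w^s_{x'}dx'\Big).
\]
Split $b_{t,x'}=b_{t/2,x'}+b^>_{x'}$, and correspondingly $d=d^<+d^>$. By \eqref{eq:b} and the bound on the support of $b_{t/2,x'}$,
\[
d(x')^2+|d^<(x')|\le Ce^{t/2}\br{y-y'}^4\br{y-x'}^{-2}.
\]
The same bound, with $x'=x$, holds for $d_0^2$. Since $e^{-Z}(1+Z)\le C(1+Z)^{-2}$, Taylor's formula yields
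\[
H(y,\xi)-H(y',\xi)=e^{\mu(f_R)}\Big(d_0H_x+\int d^>d\Lambda_x\Big)+\mathcal R,
\]
with the main term evaluated at $(y,\xi)$, and
\begin{equation}\label{eq:rem}
|\mathcal R|\le Ce^{t/2}\br{y-y'}^C\,e^{\mu(f_R)}\frac{w_x}{1+Z}\int\frac{\pi_x(dx')}{\br{y-x'}^2},\qquad\pi_x(dx')=\frac{\delta_x(dx')+w_{x'}dx'}{1+Z}.
\end{equation}
Here $\pi_x$ is a probability measure. After enlarging $C$, the bound \eqref{eq:rem} holds with the right side evaluated at either of the two configurations, and with $y$ and $y'$ interchanged.

\emph{The remainder.} We use $2|\Psi(y,\xi)\Psi(y',\xi)|\le|\Psi(y,\xi)|^2+|\Psi(y',\xi)|^2$, and in each of the two terms we evaluate \eqref{eq:rem} at the matching configuration. We then integrate out the other point by means of \eqref{eq:zeta}. The contribution of $\mathcal R$ to $\E_f[H_x\fluct g]$ is thus at most $\E_f[J_1w_x/(1+Z)]$ in absolute value, where
\[
J_1=Ce^{-t/2}\sup_{x'}\sum_{y\in\mu}\frac{\zeta(y)}{\br{y-x'}^2}\le C(1+t)e^{-t/2}\sup_Q\Big(\mu(Q)\sup_Q\zeta^{1/2}\Big).
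\]
By Hadamard's inequality and \eqref{eq:dens}, $\E_F\mu(Q)^8\le C\br{\dist(Q,\supp g)}^C$. Hence the eighth moment of the last supremum is at most $Ce^{2t}$, and $\E_FJ_1\le C(1+t)e^{-t/4}$.

\emph{The main term.} Its contribution to $\E_f[H_x\fluct g]$ is exactly
\[
\E_f\Big[\Gamma(g,f_R)H_x+\int\Gamma(g,b^>_{x'})\Lambda_x(dx')\Big].
\]
So \eqref{eq:stein} holds with $J=J_1+CJ_2+CJ_3$, where
\[
J_2=|\Gamma(g,f_R)-\cD(g,f_R)|,\qquad J_3=\sup_{x'\in RU_0}\big|\Gamma(g,b^>_{x'})-\tfrac12k_t(x-x')\big| .
\]
Lemma \ref{lem:tilt}(b,c) gives $\E_FJ_2\le C(1+t)e^{-t}$.

To treat $J_3$, note that $b^>_{x'}=a(\ell_t-\ell_{t/2})(x'-\cdot)$ and $\|\Delta g\|_\infty\|\ell_{t/2}\|_1\le Ce^{-t}$. By \eqref{eq:k} and Lemma \ref{lem:tilt}(b),
\[
\E_F\Gamma(g,b^>_{x'})=\tfrac12k_t(x-x')+O\big((1+t)e^{-t}\big).
\]
It remains to bound $u(x')=\Gamma(g,b^>_{x'})-\E_F\Gamma(g,b^>_{x'})$ uniformly. We have
\[
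\int|b_{x'}^>(y)-b_{x'}^>(y')|^2dx'\le|y-y'|^2\|\nabla b_0^>\|_2^2,
\]
and likewise for $\Delta b^>$. Integrating Lemma \ref{lem:tilt}(c) over $x'\in\C$, we obtain
\[
\E_F\|u\|_2^2\le C\|\nabla b_0^>\|_2^2\le C(1+t),\qquad\E_F\|\Delta u\|_2^2\le C\|\nabla\Delta b^>_0\|_2^2\le Ce^{-2t}.
\]
Agmon's inequality $\|u\|_\infty^2\le C\|u\|_2\|\Delta u\|_2$ now shows that $\E_FJ_3\le C(1+t)e^{-t/2}$.
\end{proof}

We now replace the scales above $e^t$ by Gaussian ones. Take $G$ independent of $\mu$, and put $Y_t(x)=G_{T-t}(x/R)$. This field has covariance $\int_t^Tk_s(x-x')ds$. Let $\psi_R\ge0$ be supported in $RU_0$ and constant on each square $Q$, and define
\[
Z_t=\cN_\gamma(T)\int\psi_R(x)e^{\gamma(V_t(x)+Y_t(x))}dx .
\]
Expectations are taken over both $G$ and $\mu$. Note that $Y_T=0$.

\begin{prop}\label{prop:compare}
If $\psi_R\le\lambda$, where $\lambda\ge1$, then for $0\le t\le T$,
\[
\big|\E_fe^{-Z_T}-\E_fe^{-Z_t}\big|\le C\big(\lambda e^{-t/15}+e^{-c\sqrt t}\big).
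\]
\end{prop}

\begin{proof}
Let $\tau\ge0$ be an integer, $j=T-\tau$, and $\cB=\cB_{\tau,1+\sqrt j}$. Consider $t\in[j-1,j]$ with $t\geq0$. The increment $Y_t-Y_j$ is independent of $Y_j$ and $\cB$. Differentiating, with the Gaussian heat equation for this increment, we get
\[
\frac d{dt}\E_f[1_\cB e^{-Z_t}]=-\gamma\int\E_f\Big[1_\cB\Big(\dot V_t(x)H_x-\frac12\int k_t(x-x')\Lambda_x(dx')\Big)\Big]dx,
\]
where $\theta=\cN_\gamma(T)\psi_Re^{\gamma Y_t}$. We condition on $G$ and apply Proposition \ref{prop:onescale}.

Let $\beta=\min(\gamma,\frac52)$. For a function $v$, let $\bar v(x)$ be its mean over the square $Q\ni x$, and put
\[
L_xv=\beta v(x)+(\gamma-\beta)\big(v(x)-\bar v(x)\big).
\]
By Jensen's inequality, $Z\ge\cN_\gamma(T)\psi_R(x)e^{\gamma(\bar V_t(x)+\bar Y_t(x))}$. Hence
\begin{equation}\label{eq:jensen}
\frac{w_x}{1+Z}\le w_xZ^{\beta/\gamma-1}\le\lambda\,\cN_\beta(T)\,e^{L_xV_t}e^{L_xY_t}.
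\end{equation}
The last two factors are independent. We have $L_xV_t=\fluct F-\cD(F,f_R)$, where $F$ is the result of applying $L_x$ to $x'\mapsto b_{t,x'}$. By \eqref{eq:b}, $F$ is regular at $x$ and $\cD(F,F)=\beta^2t+O(1)$. Lemma \ref{lem:tilt}(a) and Proposition \ref{prop:onescale} give
\[
\E_f[Je^{L_xV_t}]=\E_f[e^{L_xV_t}]\;\E_{f_R+F}J\le Ce^{\beta^2j/2-j/5}.
\]
The variable $\Xi=L_xY_t-\beta G_\tau(x/R)$ satisfies the hypothesis of Lemma \ref{lem:barrier}. Indeed, it combines an increment of $G$ over a time at most $1$ after $\tau$ with differences of $G_{T-t}$ over distances $O(e^{-\tau})$. Integrating over $x\in RU_0$, we obtain
\[
\Big|\frac d{dt}\E_f[1_\cB e^{-Z_t}]\Big|\le C\lambda\,e^{C\sqrt j-j/5}\cdot e^{(2+\beta^2/2)j}\frac{\cN_\beta(T)}{\cN_\beta(\tau)} .
\]
The expression after the dot is at most $\sqrt{1+j}$ if $\beta\le2$. If $\beta>2$, it is at most $(1+j)^2e^{(\beta-2)^2j/2}\le(1+j)^2e^{j/8}$. So the derivative is $O(\lambda e^{-j/15})$. Removing $1_\cB$ at the two ends of the interval costs $O(e^{-c\sqrt j})$. Summation over $j$ completes the proof.
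\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first identify the limit for the field $V_T$.

\begin{prop}\label{prop:local}
Assume {\rm(A)}. There is a constant $c\in(0,\infty)$, depending only on $\gamma,\sigma,h$ and $K_\infty$, such that for every $f$,
\[
R^2\cN_\gamma(T)e^{\gamma V_T(Rz)}dz\to cM^\star_\gamma
\]
in law under $\Prob_f$, on the interior of $U_0$.
\end{prop}

\begin{proof}
Let $\psi\ge0$, $\psi\not\equiv0$, be continuous with compact support in the interior of $U_0$. On each square $Q$, let $\psi_R$ be the value of $\psi(\cdot/R)$ at the centre. Put $\mathcal L_\psi(c)=\E e^{-cM^\star_\gamma(\psi)}$, which is continuous on $[0,\infty]$. We show that $\E_fe^{-Z_T}\to\mathcal L_\psi(c)$ for all such $\psi$. This gives tightness of the masses of compact sets, and so allows us to replace $\psi_R$ by $\psi(\cdot/R)$.

\emph{Step 1: the microscopic field.} Fix $t$, and let $W_t(x)$ be the stationary field $\fluct b_{t,x}$ formed from the process of $K_\infty$. By Lemma \ref{lem:KS}, $K_{f_R}-K_\infty=O(1/R)$ uniformly on $RU\times RU$. Also $\cD(b_{t,x},f_R)\to0$ uniformly. Convergence of the correlation functions therefore gives the following property.

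$(*)$ If the mutual distances of $x^1_R,\dots,x^m_R\in RU_0$ tend to infinity, then the fields $V_t(x^i_R+\cdot)$ converge in law, locally uniformly, to independent copies of $W_t$.

The same holds for distant translates of $W_t$ itself. Moreover, Lemma \ref{lem:tilt}(a) shows that for each $\beta>0$,
\begin{equation}\label{eq:mom}
C^{-1}\le e^{-\beta^2t/2}\,\E_fe^{\beta V_t(x)}\le C,\qquad x\in RU_0,
\end{equation}
with $C$ independent of $t$. Write $\nu_R=\cN_\gamma(T)e^{\gamma Y_t}dx$, so that $Z_t=\int\psi_Re^{\gamma V_t}d\nu_R$.

\emph{Step 2: the case $\gamma\le2$.} By (G1), the image of $\nu_R$ under $x\mapsto x/R$ converges to $e^{-\gamma^2t/2}M^\star_\gamma$. This measure has no atoms, so the largest $\nu_R$-mass of a disk of fixed radius in $RU$ tends to zero in probability. By $(*)$ and \eqref{eq:mom}, the variance of $Z_t$ given $G$ then tends to zero in probability, and its conditional mean is $(\E e^{\gamma W_t(0)}+o(1))\nu_R(\psi_R)$. Thus
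\[
\E_fe^{-Z_t}\to\mathcal L_\psi(c_t),\qquad c_t=e^{-\gamma^2t/2}\E e^{\gamma W_t(0)}.
\]
By \eqref{eq:mom}, $c_t$ has a limit point $c\in(0,\infty)$ as $t\to\infty$. Proposition \ref{prop:compare} gives $\E_fe^{-Z_T}\to\mathcal L_\psi(c)$.

\emph{Step 3: the case $\gamma>2$.} We keep $t$ fixed and approximate $W_t$ by fields of finite range, as is done for Gaussian noise in \cite{BH2}. Take a Poisson process of intensity $1/L$. Let $\mathcal C_i$ be its Voronoi cells, intersected with the disks of radius $L$ about their centres. With independent copies $W^i$ of $W_t$, put
\[
W^{(L)}(x)=\min\{1,\dist(x,\C\setminus\mathcal C_i)\}\,W^i(x)\quad\text{on }\mathcal C_i,
\]
and $W^{(L)}=0$ outside the cells. This field is continuous and stationary with a finite range of dependence, and $\E e^{\gamma W^{(L)}(0)}\le1+\E e^{\gamma W_t(0)}$. By (G2),
\[
\E e^{-Z^{(L)}}\to\mathcal L_\psi(c_{t,L}),\qquad Z^{(L)}=\int\psi_Re^{\gamma W^{(L)}}d\nu_R,
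\]
for some constants $c_{t,L}$. We claim that
\begin{equation}\label{eq:claim}
\lim_{L\to\infty}\limsup_{R\to\infty}\big|\E_fe^{-Z_t}-\E e^{-Z^{(L)}}\big|=0 .
\end{equation}

Choose $\beta\in(2,\gamma)$. As in \eqref{eq:jensen}, $\nu_R(Q)^{\beta/\gamma}\le\cN_\beta(T)\int_Qe^{L_xY_t}dx$. By Lemma \ref{lem:barrier}, the sum $\Sigma=\sum_{Q\subset RU_0}\nu_R(Q)^{\beta/\gamma}$ is therefore tight. The total mass of these squares is at most $\Sigma^{\gamma/\beta}$. After the $m$ heaviest are removed, at most $\Sigma^{\gamma/\beta}m^{1-\gamma/\beta}$ remains. The conditional mean of the remaining part of $Z_t$ or $Z^{(L)}$ is bounded by a constant times this number, uniformly in $L$.

It thus suffices to show that
\[
\E_f\exp\Big(-\int e^{\gamma V_t}d\nu\Big)-\E\exp\Big(-\int e^{\gamma W^{(L)}}d\nu\Big)\to0\qquad(R,L\to\infty),
\]
uniformly over deterministic measures $\nu$ of bounded mass carried by $m$ squares in $RU_0$. Given a sequence of such measures, pass to a subsequence along which the squares form clusters of fixed shape, at mutual distances tending to infinity, and the translated restrictions of $\nu$ converge weakly. By $(*)$, the restrictions of $V_t$ to the clusters converge to independent copies of $W_t$. The same is true of $W^{(L)}$, because with probability tending to one each cluster lies inside one cell, at distance at least $1$ from its boundary. This proves \eqref{eq:claim}.

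Let $c_t\in[0,\infty]$ be a limit point of $c_{t,L}$ as $L\to\infty$. Then $\E_fe^{-Z_t}\to\mathcal L_\psi(c_t)$, and $c_t<\infty$ because $Z_t$ is tight. Let $c\in[0,\infty]$ be a limit point of $c_t$ as $t\to\infty$. By Proposition \ref{prop:compare}, $\E_fe^{-Z_T}\to\mathcal L_\psi(c)$ for all $\psi$ and $f$. The error in that proposition is uniform over $\psi\le1$. Fixing a large $t$ and multiplying $\psi$ by a small number, we see that $c<\infty$.

\emph{Step 4: positivity of $c$ for $\gamma>2$.} Take $\beta_1<\beta_2<2$ so close to $2$ that
\[
2+\tfrac12\beta_2^2+\tfrac12(\gamma-\beta_2)(\beta_1+\beta_2)\ge2\gamma-\tfrac1{40}.
\]
For a set $E$, let $I_E(\beta)=e^{-(2+\beta^2/2)t}\int_Ee^{\beta V_t}dx$. Apply Step 2, with exponent $\beta_2$ and $f=0$, to the projections of Lemma \ref{lem:examples}(b) with parameter $e^t$. It follows that $e^{-(2+\beta_2^2/2)t}\int_{|x|<e^t}e^{\beta_2W_t}dx$ converges in law, as $t\to\infty$, to a strictly positive variable.

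By $(*)$, there is then $c_0>0$ with the following property. For all large $t$, all $R\ge R(t)$ and every disk $B\subset RU_0$ of radius $e^t$, we have $\Prob_f(I_B(\beta_2)\ge2c_0)\ge\frac78$. Now use \eqref{eq:mom} and Markov's inequality. There is $\eta>0$, independent of $t$, such that whenever $E\subset B$ and $|B\setminus E|\le\eta e^{2t}$, we have $I_E(\beta_2)\ge c_0$ and $I_E(\beta_1)\le C$ with probability at least $\frac34$. On this event, convexity of $\beta\mapsto\log\int_Ee^{\beta V_t}$ gives
\[
\int_Ee^{\gamma V_t}dx\ge C^{-1}e^{(2\gamma-1/40)t}.
\]

Next apply (G3) in a square on which $\psi$ is bounded below. With probability at least $\frac34$ there is a disk $B$ of radius $e^t$, in the dilated square, on which $Y_t\le m_{T-t}+C$ and on which the mean of $Y_t$ is at least $m_{T-t}-C$. Then $Y_t\ge m_{T-t}-C/\eta$ on a set $E\subset B$ as above, after enlarging $C$. This set is independent of $\mu$.

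Since $m_T-m_{T-t}\le2t$, we conclude that $\Prob_f(Z_t\ge e^{-t/20})\ge\frac12$ for large $t$ and $R\ge R(t)$. Apply Proposition \ref{prop:compare} to $e^{t/20}\psi$. Its error tends to zero as $t\to\infty$, so $\mathcal L_\psi(e^{t/20}c)<1$ for large $t$. Hence $c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
\emph{The macroscopic field.} For bounded real $f$ and $F$ we have
\[
(1-P_F)fP_F=(1-P_F)e^{F/2}(1-P)fPe^{-F/2}P_F .
\]
By \eqref{eq:onebody}, the variance of $\mu(f)$ under $\Prob_F$ is therefore at most $e^{2\|F\|_\infty}$ times its variance under $\Prob$. So under (B) all exponential moments of $\fluct f_R$ are bounded, and $\E e^{\fluct f_R}\to\E e^{\cG(f)}$. Lemma \ref{lem:tilt}(a), with $x$ far from $RU$, now shows that $\E\,\cG(g)\cG(f)=\cD(g,f)$ whenever $g$ has compact support in $\Omega$.

For $z$ near $U_0$, the function $s_z=\chi\log|z-\cdot|-\ell_0(z-\cdot)$ is smooth, depends smoothly on $z$, and is supported in $\supp\chi$. Put $S_R(z)=a\fluct(s_z)_R$. By (B) and the Banach--Steinhaus theorem, $\Var\mu(f_R)\le C\|f\|_{C^m}^2$ for some $m$ and all $f$ as in (B). Hence $S_R$ is bounded in mean square in every Sobolev norm, and it converges in law in $C(U_0)$ to the smooth field $S(z)=a\cG(s_z)$. Thus $X_n$ converges to $X=G+S$, where $G(z)=a\cG(\ell_0(z-\cdot))$ in the sense of distributions.

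Integrating \eqref{eq:k} over $t\le0$, we see that $G$ has the law of $G_\infty$. Let $M^\star_\gamma$ be its chaos; for $\gamma>2$ we sample it conditionally on all of $\cG$. Then $e^{\gamma S}M^\star_\gamma$ has the law of a constant multiple of $M_\gamma$.

Let $\mathcal M_R=R^2\cN_\gamma(T)\exp(\gamma\fluct b_{T,Rz})\,dz$. The functions $\cD(b_{T,Rz},f_R)$ converge uniformly to
\[
u_f(z)=a\cD(\ell_0(z-\cdot),f)=\E\,G(z)\cG(f).
\]
By Proposition \ref{prop:local} and the Cameron--Martin theorem,
\[
\E\big[e^{\fluct f_R}e^{-\mathcal M_R(\psi)}\big]\to\E e^{\cG(f)}\;\E e^{-cM^\star_\gamma(\psi e^{\gamma u_f})}=\E\big[e^{\cG(f)}e^{-cM^\star_\gamma(\psi)}\big].
\]
Since $f$ and $\psi$ are arbitrary, $(S_R,\mathcal M_R)$ converges in law to $(S,cM_\gamma^\star)$.

\emph{Removing the cutoff.} Write $\tilde X(x)=X_n(x/R)$. Let $\tilde X^\sigma$ be its convolution with $e^{-2\sigma}\phi(e^{-\sigma}\cdot)$. Because $\ell_0=\log|\cdot|-\log|\cdot|*\phi$, we have exactly
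\[
\tilde X^\sigma(Rz)=\fluct b_{T,Rz}+S_R(z).
\]
So we have proved (ii) for $\tilde X^\sigma$, with some constant $c_{\gamma,\sigma}\in(0,\infty)$.

On $R\Omega$ we have $\Delta\tilde X=2\pi a(\mu-K(x,x))\ge-C_2$, with $C_2$ independent of $\sigma$ and $\gamma$. The sub-mean value property and Jensen's inequality give
\[
e^{-\gamma C_2e^{2\sigma}}e^{\gamma\tilde X}\le e^{\gamma\tilde X^\sigma}\le e^{\gamma\tilde X}*e^{-2\sigma}\phi(e^{-\sigma}\cdot).
\]
Hence the measures in (ii) are tight. For any subsequential limit $M$, the variable $M(\psi)$ lies stochastically between $c_{\gamma,\sigma}M_\gamma(\psi)$ and $e^{\gamma C_2e^{2\sigma}}c_{\gamma,\sigma}M_\gamma(\psi)$, for every $\sigma$. It follows that $c_{\gamma,\sigma}$ has a limit $c_\gamma\in(0,\infty)$ as $\sigma\to-\infty$, and that (ii) holds on the interior of $U_0$. A single test function determines $c_\gamma$, so it does not depend on $U_0$ or $h$. This proves (ii).

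\emph{The maximum.} Let $\Theta=\sup_DX_n-m_T$ and $\mathcal Z_\gamma(D)=\int_{RD}e^{\gamma(\tilde X-m_T)}dx$. Let $D'$ be a small neighbourhood of $\overline D$ with boundary of area zero. The function $e^{\gamma(\tilde X(x)+C_2|x-x_0|^2)}$ is subharmonic. Its means over disks of radius $\gamma^{-1/2}$ about points $x_0\in RD$ give $e^{\gamma\Theta}\le C\gamma\mathcal Z_\gamma(D')$, with $C$ independent of $\gamma$. Trivially $\mathcal Z_\gamma(D)\le e^{(\gamma-3)\Theta}\mathcal Z_3(D)$ for $\gamma>3$. Thus
\begin{equation}\label{eq:max}
\frac{\log\mathcal Z_\gamma(D)-\log\mathcal Z_3(D)}{\gamma-3}\le\Theta\le\frac{\log(C\gamma\mathcal Z_\gamma(D'))}\gamma .
\end{equation}
By (ii) and \eqref{eq:frozen}, $\mathcal Z_\gamma(D)$ converges in law to $c'_\gamma M_2(D)^{\gamma/2}\mathsf S_\gamma$, and similarly for $D'$. Here $c'_\gamma\in(0,\infty)$, and $\mathsf S_\gamma$ is an independent stable variable with $\E e^{-s\mathsf S_\gamma}=\exp(-s^{2/\gamma})$. In particular $\Theta$ is tight.

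As $\gamma\to\infty$, the variable $\mathsf S_\gamma^{2/\gamma}$ converges in law to $1/\mathsf E$, where $\mathsf E$ is standard exponential. Let $\Theta_\infty$ be a subsequential limit of $\Theta$, and let $\alpha\in[-\infty,\infty]$ be a limit point of $\gamma^{-1}\log c'_\gamma$. By \eqref{eq:max}, $\Theta_\infty$ lies stochastically between
\[
\alpha+\tfrac12\log\big(M_2(D)/\mathsf E\big)\qquad\text{and}\qquad\alpha+\tfrac12\log\big(M_2(D')/\mathsf E\big).
\]
So $\alpha$ is finite. Letting $D'$ shrink to $\overline D$, we obtain
\[
\Prob(\Theta_\infty\le y)=\E\exp\big(-e^{2\alpha}e^{-2y}M_2(D)\big).
\]
This holds for every subsequential limit with the same $\alpha$, which proves (i).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:univ}]
For the Polyanalytic Ginibre ensembles, (A) is Lemma \ref{lem:examples}(a) and (B) is \eqref{eq:HW}. Take $\chi=1$ on $2\D$. With probability tending to one there are no particles outside $2\D$, and the cutoff changes $\E\log|p_n|$ by $o(1)$, uniformly on $\D$. So Theorem \ref{thm:main} follows from Theorem \ref{thm:gen}.

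For Theorem \ref{thm:univ}, apply Lemma \ref{lem:examples}(b) with a disk containing $\supp\chi$. On this disk Lemma \ref{lem:tilt}(a) gives $\log\E e^{\fluct f_R}\to\frac12\cD(f,f)$, and hence (B). Theorem \ref{thm:gen} applies to the finite rank processes. Their restrictions to $R\supp\chi$ are within total variation distance $o(1)$ of the infinite process, and the centrings differ by $o(1)$ uniformly.
\end{proof}

\end{document}
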